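\documentclass[12pt]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\sig}{\Sigma}
\newcommand{\n}{\nabla}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title[The first Steklov eigenvalue and packings of the sphere]
{The first Steklov eigenvalue, conformal welding, and packings of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp form of Weinstock's inequality for surfaces of genus zero with any number of boundary components. To each length $\ell\leq 2\pi$ we associate, by means of a catenoid, a spherical cap of area $A(\ell)$. If the boundary components of a surface have lengths $L_1,\ldots,L_k$ and $\sigma_1$ is its first nonzero Steklov eigenvalue, then $\sum A(\sigma_1L_i)\leq 4\pi$. We determine all cases of equality. Conversely, every packing of the sphere by caps of areas $A(\ell_i)$ produces a surface with $\sigma_1L_i\geq\ell_i$. For annuli the inequality gives the best constant for every prescribed ratio of the boundary lengths. In particular it gives a short direct proof of the theorem of Fraser and Schoen that the critical catenoid maximizes $\sigma_1L$. For every $k$ it gives an explicit upper bound for $\sigma_1L$ which is attained for $k=1,2$ and increases to the optimal constant $8\pi$ as $k\to\infty$.
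\end{abstract}

\maketitle

\section{Introduction}

Let $\sig$ be a compact Riemannian surface of genus zero with $k$ boundary components, and let $\sigma_1$ be the first nonzero eigenvalue of its Dirichlet-to-Neumann map. We study how long the boundary can be when $\sigma_1$ is given. For $k=1$ the answer is Weinstock's inequality $\sigma_1L(\p\sig)\leq2\pi$ \cite{W}. Fraser and Schoen \cite{FS1} proved that $\sigma_1L(\p\sig)<2\pi k$ for $k\geq 2$. They also found the best rotationally symmetric annulus for each ratio of the boundary lengths, and conjectured that the best of these, the critical catenoid, is optimal among all annuli. They proved this in \cite{FS2} by constructing a maximizing metric and then classifying the free boundary minimal annuli which are immersed by first eigenfunctions. (Parise and Zhu \cite{PZ} have recently classified all embedded ones.)

Less is known for $k\geq3$. Maximizing metrics exist (see \cite{FS2} and Karpukhin, Kusner, McGrath, and Stern \cite{KKMS}), but they are not known explicitly. Kokarev \cite{K} proved that $\sigma_1L\leq8\pi$, and Girouard and Lagac\'e \cite{GL} showed that $8\pi$ is the best constant independent of $k$; see also Girouard, Karpukhin, and Lagac\'e \cite{GKL}. Karpukhin and Stern \cite{KS} showed that the maximum differs from $8\pi$ by a quantity of order $k^{-1}\log k$, with unspecified constants. Kao, Osting, and Oudet \cite{KOO} computed the maximum numerically for a range of $k$.

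Here we show that the theorems of Weinstock, of Fraser and Schoen, and of Kokarev in genus zero all follow from a single sharp inequality, which concerns the individual lengths $L_1,\ldots,L_k$ of the boundary components. Given $\ell<2\pi$, take the catenoid which meets the unit sphere orthogonally along a circle of length $\ell$, and follow it into the ball as far as the circle closest to the origin. Seen from the origin, this second circle bounds a spherical cap around the first. Let $A(\ell)$ be the area of this cap, and put $A(2\pi)=4\pi$. Our main result (Theorem \ref{theorem:packing}) is that
\begin{equation}\label{eq:main}
        \sum_{i=1}^k A(\sigma_1L_i)\leq 4\pi .
\end{equation}
Thus the caps belonging to the boundary components have total area at most that of the sphere. We also prove a converse (Theorem \ref{theorem:converse}): if caps of areas $A(\ell_1),\ldots,A(\ell_k)$ can be placed disjointly on the sphere, then there is a surface with $\sigma_1L_i\geq\ell_i$ for all $i$. It follows that \eqref{eq:main} is sharp for each $k$.

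When $k=2$, equality holds in \eqref{eq:main} exactly for the one-parameter family of annuli found in \cite{FS1}. So each of them is the unique maximizer among all annuli with its ratio of boundary lengths (Corollary \ref{cor:annulus}). To our knowledge this was known only for the ratio one. For general $k\geq2$ we deduce (Corollary \ref{cor:total}) that
\[
   \sigma_1L(\p\sig)\leq B_k:=2\pi k\tanh T_k,
\]
where $T_k>0$ is defined by
\[
   \coth T_k-T_k=\frac{k(k-2)}{4(k-1)}+\frac12\log(k-1).
\]
The number $B_2$ is the value for the critical catenoid, and $B_k$ increases to $8\pi$. For $k\geq3$ the bound is not attained, and we do not determine the exact maximum of the total length. The following comparison with the numerical values of \cite{KOO} indicates that little is lost.
\[
\begin{array}{c|cccccc}
k&2&3&4&5&12&20\\ \hline
\min\{2\pi k,8\pi\}&12.57&18.85&25.13&25.13&25.13&25.13\\
B_k&10.47&12.44&13.74&14.70&18.08&19.74\\
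\text{computed maximum}&10.47&12.01&13.67&14.47&18.07&19.71
\end{array}
\]

The proof uses neither the existence of maximizing metrics nor the theory of minimal surfaces. In Section \ref{section:weld} we attach a flat disk isometrically along each boundary component and uniformize the resulting sphere. As test functions we take the potentials of charges and dipoles at the centers of the disks. When these are arranged isotropically in $\mathbb{R}^3$, the shapes of the disks drop out of the total energy. What remains is an inequality for $k$ points of $S^2$, which we analyze in Section \ref{section:packing}.

Several ingredients have classical sources. The normalization by a conformal map of the sphere is that of Hersch \cite{H}. The use of Dirichlet's principle for functions with poles follows Nehari's treatment \cite{N} of the Grunsky inequalities and of nonoverlapping domains. The energy of the points is defined by Berg's kernel \cite{B}, and we bound it by adapting the smearing argument of Lieb and Narnhofer \cite{LN}. The construction in Section \ref{section:converse} is modeled on the coated spheres of Hashin and Shtrikman \cite{HS}.

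\section{Catenoids and spherical caps}\label{section:caps}

Throughout the paper $\sig$ is a compact connected orientable surface of genus zero with a smooth metric. Its boundary components are $\Gamma_1,\ldots,\Gamma_k$, with lengths $L_1,\ldots,L_k$. The eigenvalue $\sigma_1$ is the largest constant such that
\begin{equation}\label{eq:poincare}
    \sigma_1\int_{\p\sig}(f-\bar f)^2\,ds\leq\int_\sig|\n f|^2
\end{equation}
for all $f\in H^1(\sig)$, where $\bar f$ is the mean value of $f$ on $\p\sig$. We call two surfaces {\it equivalent} if there is a conformal diffeomorphism between them which multiplies arclength on the whole boundary by one constant. Equivalent surfaces have the same numbers $\sigma_1L_i$.

Consider the functions
\[
   a(y)=\artanh y+\frac{y}{1-y^2},\qquad b(\mu)=\frac1\mu-\artanh\mu .
\]
We have $a'(y)=2(1-y^2)^{-2}$ and $b'(\mu)=-\mu^{-2}(1-\mu^2)^{-1}$. Thus $a$ is an increasing bijection of $(-1,1)$ onto $\mathbb{R}$, and $b$ is a decreasing bijection of $(0,1)$ onto $\mathbb{R}$. For $w\in(0,2)$ we always write
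\begin{equation}\label{eq:notation}
    y=1-w,\qquad q=1-y^2=w(2-w),\qquad u=\artanh y .
\end{equation}
The cap $\{x\in S^2: x\cdot p>y\}$ with center $p$ has area $2\pi w$.

\begin{definition}
Let $\mu(w)$ be the solution of $b(\mu)=a(1-w)$. This is an increasing bijection of $(0,2)$ onto $(0,1)$. Define $A:(0,2\pi]\to(0,4\pi]$ by
\[
      A(2\pi\mu(w))=2\pi w,\qquad A(2\pi)=4\pi .
\]
\end{definition}

With $\mu=\mu(w)$ we put $T=\artanh\mu$ and $S=T+u$. The defining equation reads $\coth T-T=a(y)$, or equivalently
\begin{equation}\label{eq:S}
       S=\frac1\mu-\frac yq .
\end{equation}
To recover the description given in the introduction, consider the catenoid
\[
    X(t,\theta)=(\cosh t\cos\theta,\ \cosh t\sin\theta,\ t+a(y)).
\]
At $t=T$ the vector $X$ is tangent to the meridian, and the circle $t=T$ has radius $\mu|X|$. At $t=-u$ the vector $X$ is normal to the catenoid, and $X_3=y|X|$.

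\begin{lemma}\label{lemma:concave}
For all $w\in(0,2)$ we have $S>1$. The function $\mu(w)$ is strictly concave.
\end{lemma}

\begin{proof}
If $y\leq0$, then $S>1$ by \eqref{eq:S}. If $y>0$ and $S\leq1$, then \eqref{eq:S} gives $\mu\geq q/(q+y)\geq1-y$. Hence $S=T+u>\mu+y\geq1$, a contradiction.

Differentiating the defining equation we find
\[
   \mu'=\frac{2\mu^2(1-\mu^2)}{q^2},\qquad
   \frac{\mu''}{\mu'}=-\frac4{q^2}\left[yq-\mu(1-2\mu^2)\right].
\]
We must therefore show that $yq>\mu(1-2\mu^2)$.

Suppose first that $y\geq4/5$. If $\mu\geq yq$, then \eqref{eq:S} gives $S\leq1/y\leq5/4$. On the other hand $S>u+\mu\geq u+yq$. The last expression increases with $y$ and exceeds $1.38$ at $y=4/5$. This contradiction shows that $yq>\mu$.

The remaining values of $y$ are covered by the following table. In each of the first four rows, the lower bound $\mu_0$ for $\mu$ holds because $b(\mu_0)$ exceeds the value of $a$ at the right endpoint of the interval. The last column uses the fact that $\mu(1-2\mu^2)$ has its maximum at $\mu=6^{-1/2}$ and decreases afterwards.
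\[
\begin{array}{c|c|c|c}
y&\mu>&yq>&\mu(1-2\mu^2)<\\ \hline
(-1,-1/3]&0.9&-0.39&-0.55\\
{[-1/3,0]}&0.83&-0.30&-0.31\\
(0,1/5]&0.71&0&0\\
{[1/5,1/3]}&0.65&0.19&0.11\\
{[1/3,4/5]}&0&0.28&0.273
\end{array}
\]
This proves the lemma.
\end{proof}

\begin{example}\label{example:annuli}
Suppose that $w_1+w_2=2$, and let $\mu_i=\mu(w_i)=\tanh T_i$. Since $y_2=-y_1$ and $a$ is odd,
\begin{equation}\label{eq:annuli}
     T_1+T_2=\coth T_1+\coth T_2 .
\end{equation}
Give $[-T_1,T_2]\times S^1$ a metric conformal to $dt^2+d\theta^2$ whose arclength on the two boundary circles is $\mu_1\,d\theta$ and $\mu_2\,d\theta$. The functions $\cosh t\cos\theta$, $\cosh t\sin\theta$, and $t-T_2+\coth T_2$ are Steklov eigenfunctions with eigenvalue $1$.

There is only one nonzero eigenvalue with a rotationally symmetric eigenfunction. Among the other Fourier modes the lowest eigenvalue belongs to $\cosh t\,e^{\pm i\theta}$, because $\cosh t$ is positive. Hence $\sigma_1=1$ and $A(L_1)+A(L_2)=4\pi$. These are the annuli of \cite[Section 3]{FS1}, where $1/\mu_i$ is denoted by $t_i$. The one with $w_1=w_2=1$ is equivalent to the critical catenoid.
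\end{example}

\section{Attaching disks to the boundary}\label{section:weld}

In this section we assume that $k\geq2$, that the metric is scaled so that $\sigma_1=1$, and that $\mu_1,\ldots,\mu_k\in(0,1)$ are any numbers with
\[
       L_i\geq2\pi\mu_i .
\]
We put $T_i=\artanh\mu_i$.

Along each $\Gamma_i$ attach a Euclidean disk $D_i$ of circumference $L_i$ by an isometry of the boundaries. In normal coordinates along the curves $\Gamma_i$ the resulting closed surface has a Lipschitz metric, so it has isothermal coordinates of class $C^{1,\alpha}$ (see \cite{C}). By the uniformization theorem we may identify it conformally with the unit sphere $S^2\subset\mathbb{R}^3$. We obtain conformal embeddings $\Phi_i$ of the closed unit disk, with disjoint images $D_i\subset S^2$. The complement of their interiors is $\sig$, and each $\Phi_i(e^{i\theta})$ parametrizes $\Gamma_i$ proportionally to the original arclength. Let
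\[
      p_i=\Phi_i(0),\qquad \ep_i=|\p_x\Phi_i(0)| .
\]
We are still free to compose with a conformal transformation of $S^2$.

For $f\in H^1(S^2)$, let $\alpha_i(f)\in\mathbb{R}$ and $\beta_i(f)\in\mathbb{R}^2$ be the value and the gradient at $0$ of the harmonic extension of $f(\Phi_i(e^{i\theta}))$. These are its Fourier coefficients of orders $0$ and $1$, and therefore
\[
   \int_{\Gamma_i}(f-\bar f)^2\,ds\geq L_i\left[(\alpha_i-\bar f)^2+\tfrac12|\beta_i|^2\right],
   \qquad \int_{D_i}|\n f|^2\geq\pi|\beta_i|^2 .
\]
Combining these with \eqref{eq:poincare} we get
\begin{equation}\label{eq:closed}
    \int_{S^2}|\n f|^2\geq\sum_i\left[2\pi\mu_i(\alpha_i-\bar f)^2+\pi(1+\mu_i)|\beta_i|^2\right].
\end{equation}

We now write down the dual form of \eqref{eq:closed}. Let $G(x,x')=-\frac1{2\pi}\log|x-x'|$, where the distance is that of $\mathbb{R}^3$. On $S^2$ we have $-\Delta_xG=\delta_{x'}-1/4\pi$. For $z,z'$ in the open unit disk set
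\begin{align*}
    H_{ij}(z,z')&=G(\Phi_i(z),\Phi_j(z'))\qquad (i\neq j),\\
    H_{ii}(z,z')&=-\frac1{2\pi}\log\frac{|\Phi_i(z)-\Phi_i(z')|}{|z-z'|}
                       -\frac1{2\pi}\log|1-z\bar z'| .
\end{align*}
Thus $H_{ii}$ is obtained from $G(\Phi_i(z),\Phi_i(z'))$ by subtracting the Dirichlet Green's function $G_0(z,z')$ of the unit disk.

In a stereographic coordinate, $\Phi_i$ is a univalent function $\phi$. The logarithm in the first term of $H_{ii}$ is then the sum of $\log|(\phi(z)-\phi(z'))/(z-z')|$, a function of $z$, and a function of $z'$. So this term is smooth, and it is annihilated by $\n_z\cdot\n_{z'}=2(\p_z\p_{\bar z'}+\p_{\bar z}\p_{z'})$. It follows that
\begin{equation}\label{eq:self}
     H_{ii}(0,0)=-\frac1{2\pi}\log\ep_i,\qquad
     (\n_z\cdot\n_{z'}H_{ii})(0,0)=\frac1\pi .
\end{equation}

\begin{lemma}\label{lemma:dual}
Let $c_i\in\mathbb{R}$ with $\sum c_i=0$, let $v_i\in\mathbb{R}^2$, and put $\cD_if=c_if(0)+v_i\cdot\n f(0)$. Then
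\begin{equation}\label{eq:dual}
    \sum_{i,j}\cD_i^z\cD_j^{z'}H_{ij}\leq
    \sum_i\left[\frac{c_i^2}{2\pi\mu_i}+\frac{|v_i|^2}{\pi(1+\mu_i)}\right].
\end{equation}
Suppose that all $v_i$ vanish, that no $c_i$ vanishes, and that equality holds. Then for each $i$ we have $L_i=2\pi\mu_i$, and $\sum_jc_jG(\cdot,p_j)$ is constant on $\Gamma_i$.
\end{lemma}

\begin{proof}
Let $U_0(x)=\sum_j\cD_j^{z'}G(x,\Phi_j(z'))$. Define $U=U_0$ on $\sig$, and define $U$ on $D_i$ by
\[
    U\circ\Phi_i=U_0\circ\Phi_i-\cD_i^{z'}G_0(\cdot,z')=\sum_j\cD_j^{z'}H_{ij}(\cdot,z').
\]
The function $U$ is continuous and piecewise $C^1$. Since $\sum c_j=0$, it is harmonic away from the curves $\Gamma_i$. Along $\Gamma_i$, the jump of its normal derivative is $\cD_i$ applied to the Poisson kernel of the disk. Hence
\[
     \int_{S^2}\n U\cdot\n f=\sum_i\left[c_i\alpha_i(f)+v_i\cdot\beta_i(f)\right]
\]
for all $f\in H^1(S^2)$. Taking $f=U$, we see that the left side of \eqref{eq:dual} equals $E=\int_{S^2}|\n U|^2$.

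Let $R$ be the right side of \eqref{eq:dual}. Since $\sum c_i=0$, the Cauchy--Schwarz inequality and \eqref{eq:closed} give
\[
    E=\sum_i\left[c_i(\alpha_i(U)-\bar U)+v_i\cdot\beta_i(U)\right]\leq R^{1/2}E^{1/2}.
\]
This proves \eqref{eq:dual}.

Under the additional hypotheses, every inequality in the chain
\[
    \frac{E^2}R\leq\sum_i2\pi\mu_i(\alpha_i-\bar U)^2\leq\sum_iL_i(\alpha_i-\bar U)^2
    \leq\int_\sig|\n U|^2\leq E
\]
is an equality. The first shows that $\alpha_i-\bar U$ is a nonzero multiple of $c_i/\mu_i$. The second then gives $L_i=2\pi\mu_i$. The last shows that $U$ is constant on each $D_i$.
\end{proof}

We apply the lemma three times, once for each coordinate of $\mathbb{R}^3$. Define
\[
       K(s)=-s\log(2-2s)-1,\qquad s_{ij}=p_i\cdot p_j .
\]

\begin{lemma}\label{lemma:points}
If $q_i$ and $d_i$ are real numbers with $\sum q_ip_i=0$, then
\begin{multline}\label{eq:points}
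    \sum_{i\neq j}q_iq_jK(s_{ij})+\sum_{i\neq j}(q_i+d_i)(q_j+d_j)-2\sum_iq_id_i\\
    \leq\sum_i\left[2q_i^2\Big(\frac1{\mu_i}+\log\ep_i\Big)+\frac{4d_i^2}{\ep_i^2}e^{-2T_i}\right].
\end{multline}
Here and below, sums over $i\neq j$ are taken over ordered pairs.
\end{lemma}

\begin{proof}
For $m=1,2,3$ we use \eqref{eq:dual} with
\[
     c_i^m=q_ip_i^m,\qquad v_i^m=d_i\ep_i^{-2}\n\Phi_i^m(0).
\]
We add the three inequalities and multiply by $4\pi$. Since $\Phi_i$ is conformal and $|\Phi_i|=1$,
\[
   \sum_m(c_i^m)^2=q_i^2,\qquad\sum_mc_i^mv_i^m=0,\qquad
   \sum_mv_i^m\otimes v_i^m=d_i^2\ep_i^{-2}I .
\]
The right side is therefore
\[
    \sum_i\left[\frac{2q_i^2}{\mu_i}+\frac{8d_i^2}{\ep_i^2(1+\mu_i)}\right].
\]
By \eqref{eq:self}, the terms with $i=j$ on the left contribute $\sum_i[-2q_i^2\log\ep_i+4d_i^2\ep_i^{-2}]$.

For the other terms, note that the three functionals $\cD_i^m$ applied to $f\circ\Phi_i$ are the components of the vector $q_if(p_i)p_i+d_i\n f(p_i)$. Write $4\pi G(x,x')=g(x\cdot x')$, where $g(s)=-\log(2-2s)$. With $s=s_{ij}$, the pair $(i,j)$ contributes
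\[
   q_iq_j\,sg+(q_id_j+q_jd_i)(1-s^2)g'+d_id_j\left[(1+s^2)g'-s(1-s^2)g''\right].
\]
Since $g'=(1-s)^{-1}$, this equals
\[
   q_iq_j(K(s)+1)+(q_id_j+q_jd_i)(1+s)+d_id_j .
\]
The condition $\sum q_ip_i=0$ gives $\sum_{i\neq j}(q_id_j+q_jd_i)s_{ij}=-2\sum_iq_id_i$. Finally $8/(1+\mu_i)-4=4e^{-2T_i}$, and \eqref{eq:points} follows.
\end{proof}

The only trace of the conformal structure left in \eqref{eq:points}, apart from the points $p_i$, is in the numbers $\ep_i$. A suitable choice of the $d_i$ removes these as well.

\begin{proposition}\label{prop:energy}
Let $w_1,\ldots,w_k$ be positive numbers with $\sum w_i=2$, and define $y_i$, $q_i$, $u_i$ by \eqref{eq:notation}. After a conformal transformation of $S^2$ we have $\sum q_ip_i=0$ and
\begin{equation}\label{eq:energy}
    \sum_{i\neq j}q_iq_jK(s_{ij})\leq\sum_iq_i^2\left[2b(\mu_i)-4a(y_i)+2\log2-1\right].
\end{equation}
If equality holds, then it holds in each of the three applications of Lemma \ref{lemma:dual}.
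\end{proposition}

\begin{proof}
We have $q_i=w_i\sum_{j\neq i}w_j$. If $k=2$, then $q_1=q_2$, and we make $p_1$ and $p_2$ antipodal. If $k\geq3$, then $q_j>w_iw_j$ for $j\neq i$, so $q_i<\sum_{j\neq i}q_j$. The function
\[
      \xi\mapsto\sum_iq_i\log\frac{|p_i-\xi|^2}{1-|\xi|^2}
\]
on the open unit ball then tends to $+\infty$ at the boundary, and so it has a minimum. The logarithms are Busemann functions of the hyperbolic metric, so after a conformal transformation the minimum is at the origin. The gradient there is $-2\sum q_ip_i$. Thus in both cases we can arrange that $\sum q_ip_i=0$.

Now take $d_i=\frac12q_i\ep_ie^{T_i}$, and define $\tau_i>0$ by $d_i=\tau_iw_i^2$. Since $w_i^2/q_i=e^{-2u_i}$, we have $\ep_i=2\tau_ie^{-T_i-2u_i}$. The right side of \eqref{eq:points} becomes
\[
    \sum_iq_i^2\left[2b(\mu_i)+2\log2+2\log\tau_i-4u_i+1\right].
\]
Put $x_i=w_i^2(\tau_i-1)$, so that $q_i+d_i=2w_i+x_i$. Using $\sum w_i=2$ we compute
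\begin{multline*}
    \sum_{i\neq j}(q_i+d_i)(q_j+d_j)-2\sum_iq_id_i\\
    =\sum_i\left[4y_iq_i+2q_i^2+2q_i^2(\tau_i-1)\right]+\sum_{i\neq j}x_ix_j .
\end{multline*}
Recall that $a(y_i)=u_i+y_i/q_i$, and let $N(\tau)=\tau-1-\log\tau\geq0$. Then \eqref{eq:points} is precisely \eqref{eq:energy} with the quantity
\[
     Z=2\sum_iq_i^2N(\tau_i)+\sum_{i\neq j}w_i^2w_j^2(\tau_i-1)(\tau_j-1)
\]
added to its left side. From the identity $N(\tau\tau')=N(\tau)+N(\tau')+(\tau-1)(\tau'-1)$ we obtain
\[
   Z=2\sum_i\Big(q_i^2-w_i^2\sum_{j\neq i}w_j^2\Big)N(\tau_i)
       +\sum_{i\neq j}w_i^2w_j^2N(\tau_i\tau_j).
\]
This is nonnegative because $q_i=w_i\sum_{j\neq i}w_j$. Both assertions follow.
\end{proof}

\section{The packing inequality}\label{section:packing}

We next bound the left side of \eqref{eq:energy} from below. The spherical caps enter at this point.

\begin{lemma}\label{lemma:smear}
Let $k\geq2$, let $w_i>0$ with $\sum w_i=2$, and let $p_1,\ldots,p_k$ be distinct points of $S^2$ with $\sum q_ip_i=0$. Then
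\[
    \sum_{i\neq j}q_iq_jK(p_i\cdot p_j)\geq\sum_iq_i^2\left[2\log2-1-2a(y_i)\right].
\]
The inequality is strict if $k\geq3$.
\end{lemma}

\begin{proof}
Let $\cL=-\Delta-2$ on $S^2$. On functions of $s=x\cdot p$ we have $\Delta f=((1-s^2)f')'$. A computation, taking account of the logarithmic singularity, gives
\[
      \cL\,K(x\cdot p)=4\pi\delta_p-3\,x\cdot p .
\]
Let $C_i=\{x\cdot p_i>y_i\}$. Define $h_i=0$ outside $C_i$, and in $C_i$, with $s=x\cdot p_i$, define
\[
    h_i=2q_i\int_{y_i}^s\left(a(t)-a(y_i)\right)dt
        =2+2q_i\left[s\artanh s-1-a(y_i)s\right].
\]
The first expression shows that $h_i>0$ in $C_i$ and that $h_i$ is $C^1$ across $\p C_i$. Both $s$ and $s\artanh s-1$ are annihilated by $\cL$ away from the poles, so the second expression shows that
\[
      \cL h_i=4\pi q_i\delta_{p_i}-4\cdot1_{C_i}.
\]

Now set
\[
     \vp=2+\sum_i\left(q_iK(x\cdot p_i)-h_i\right),\qquad \chi=\sum_i1_{C_i}-1 .
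\]
The singularities cancel, and the balancing condition gives $\cL\vp=4\chi$. In particular $\vp\in W^{2,r}$ for every finite $r$. Evaluating at $p_i$ we find
\begin{equation}\label{eq:value}
   \vp(p_i)=-q_i\left[2\log2-1-2a(y_i)\right]
      +\sum_{j\neq i}\left(q_jK(p_i\cdot p_j)-h_j(p_i)\right).
\end{equation}
The areas of the caps add up to $4\pi$, so $\int\chi=0$ and hence $\int\vp=0$. Since the first nonzero eigenvalue of $S^2$ is $2$, it follows that $\int\vp\,\cL\vp\geq0$. By Green's formula,
\begin{align*}
    4\pi\sum_iq_i\vp(p_i)&=\sum_i\int h_i\,\cL\vp+4\sum_i\int_{C_i}\vp\\
       &=4\sum_{i\neq j}\int_{C_j}h_i+\int\vp\,\cL\vp\geq0 .
\end{align*}
Together with \eqref{eq:value} and $h_j\geq0$, this proves the inequality.

If equality holds, the open caps are disjoint. Since their total area is $4\pi$, their closures cover the sphere, and so $\p C_1$ is covered by the other closed caps. Two closed caps with disjoint interiors meet in at most one point unless they are complementary. Hence one of the caps is complementary to $C_1$, and $k=2$.
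\end{proof}

We can now prove the main theorem. For $k=1$ the inequality is that of Weinstock.

\begin{theorem}\label{theorem:packing}
Let $\sig$ be a compact surface of genus zero with $k\geq2$ boundary components, of lengths $L_1,\ldots,L_k$. Then $\sigma_1L_i<2\pi$ for each $i$, and
\[
       \sum_{i=1}^kA(\sigma_1L_i)\leq4\pi .
\]
Equality holds if and only if $k=2$ and $\sig$ is equivalent to one of the annuli of Example \ref{example:annuli}.
\end{theorem}

\begin{proof}
Scale so that $\sigma_1=1$, and let $A_i=A(\min\{L_i,2\pi\})$. Suppose that $\sum A_i\geq4\pi$. It suffices to show that $\sig$ is then equivalent to one of the annuli of Example \ref{example:annuli}. Indeed, those annuli satisfy $L_i<2\pi$ and $\sum A_i=4\pi$, while $\sum A_i<4\pi$ implies that every $L_i$ is less than $2\pi$.

Choose $w_i>0$ with $2\pi w_i\leq A_i$ and $\sum w_i=2$, and put $\mu_i=\mu(w_i)$. Then $L_i\geq2\pi\mu_i$ and $b(\mu_i)=a(y_i)$. Thus the upper bound in Proposition \ref{prop:energy} coincides with the lower bound in Lemma \ref{lemma:smear}, and equality holds in both. In particular $k=2$.

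We may assume that $p_1=-p_2=(0,0,1)$. Let $q=q_1=q_2$. The third application of Lemma \ref{lemma:dual} has $c_1=-c_2=q$ and $v_1=v_2=0$, and equality holds in it. Hence $L_i=2\pi\mu_i$, and
\[
     q\,G(\cdot,p_1)-q\,G(\cdot,p_2)=-\frac q{2\pi}\log|\zeta|
\]
is constant on each $\Gamma_i$. Here $\zeta$ is a stereographic coordinate with $\zeta(p_1)=0$ and $\zeta(p_2)=\infty$.

So the $\Gamma_i$ are circles centered at $\zeta=0$, and $\Phi_1$ and $\Phi_2$ are linear in the coordinates $\zeta$ and $1/\zeta$ respectively. It follows that $\sig$ is conformal to $[0,M]\times S^1$ for some $M$, with arclength $\mu_i\,d\theta$ on $\Gamma_i$. The function $U$ of Lemma \ref{lemma:dual} has energy $q^2M/2\pi$. Equality in \eqref{eq:dual}, together with \eqref{eq:annuli}, therefore gives
\[
      M=\mu_1^{-1}+\mu_2^{-1}=T_1+T_2 .
\]
This is the annulus of Example \ref{example:annuli}.
\end{proof}

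\begin{remark}
For $k=2$ the inequality can be read off from Lemma \ref{lemma:points}. Make the points antipodal and put $M=\log(4/\ep_1\ep_2)$. The choice $q_i=0$, $d_i=\ep_ie^{T_i}$ and the choice $q_i=1$, $d_i=0$ give the two halves of
\[
      T_1+T_2\leq M\leq\coth T_1+\coth T_2 .
\]
Thus $b(\mu_1)+b(\mu_2)\geq0$, which is equivalent to $A(2\pi\mu_1)+A(2\pi\mu_2)\leq4\pi$.
\end{remark}

\begin{corollary}\label{cor:annulus}
For each $\alpha>0$ there is exactly one $w\in(0,2)$ with $\mu(w)/\mu(2-w)=\alpha$. Every annulus with $L_1/L_2=\alpha$ satisfies
\[
      \sigma_1L(\p\sig)\leq2\pi\left(\mu(w)+\mu(2-w)\right).
\]
Equality holds if and only if it is equivalent to the corresponding annulus of Example \ref{example:annuli}.
\end{corollary}

\begin{proof}
The ratio $\mu(w)/\mu(2-w)$ increases from $0$ to $\infty$, which gives the first assertion. If $\sigma_1L(\p\sig)$ is at least the stated bound, then $\sigma_1L_1\geq2\pi\mu(w)$ and $\sigma_1L_2\geq2\pi\mu(2-w)$. So we are in the case of equality in Theorem \ref{theorem:packing}.
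\end{proof}

\begin{corollary}\label{cor:total}
Every compact surface of genus zero with $k\geq2$ boundary components satisfies
\[
       \sigma_1L(\p\sig)\leq B_k=2\pi k\,\mu(2/k).
\]
Equality holds if and only if $k=2$ and $\sig$ is equivalent to the critical catenoid.
\end{corollary}

\begin{proof}
Write $\sigma_1L_i=2\pi\mu(w_i)$. By Theorem \ref{theorem:packing} we have $\sum w_i\leq2$. Since $\mu$ is increasing and strictly concave, $\sum\mu(w_i)\leq k\mu(2/k)$, with equality only if every $w_i$ equals $2/k$. In that case equality also holds in Theorem \ref{theorem:packing}.
\end{proof}

This agrees with the formula in the introduction, since
\[
     a(1-2/k)=\frac{k(k-2)}{4(k-1)}+\frac12\log(k-1).
\]
As $w\to0$ we have $a(1-w)\sim1/(2w)$ and hence $\mu(w)\sim2w$. By concavity, $B_k$ increases to $8\pi$.

If a free boundary minimal surface in the unit ball is immersed by first Steklov eigenfunctions, then $\sigma_1=1$ and the area is half of the boundary length \cite{FS1}. We therefore have the following.

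\begin{corollary}
Let $\sig$ be a free boundary minimal surface in $B^n$ of genus zero with $k\geq2$ boundary components, immersed by first Steklov eigenfunctions. Then $\sum A(L_i)\leq4\pi$, and the area of $\sig$ is at most $B_k/2$. In particular, the area is less than $2\pi$ when $k=3$.
\end{corollary}

The last assertion holds because $b(2/3)<a(1/3)$, so that $\mu(2/3)<2/3$ and $B_3<4\pi$. The corollary applies to the maximizing surfaces of \cite{FS2} and \cite{KKMS}. A conjecture of Fraser and Li \cite{FL} predicts that its hypothesis on the eigenfunctions holds for all embedded surfaces in $B^3$.

\begin{remark}
Proposition \ref{prop:energy} retains information about the points which Lemma \ref{lemma:smear} discards. Suppose that $\sigma_1L_i=2\pi\mu$ for all $i$. Taking $w_i=2/k$ we obtain
\[
    b(\mu)\geq2a(1-2/k)+\frac12-\log2+\frac1{2k}\min\sum_{i\neq j}K(p_i\cdot p_j),
\]
where the minimum is over configurations with $\sum p_i=0$. We have $K''=(1-s)^{-1}+(1-s)^{-2}$, so $K$ becomes absolutely monotonic after adding an affine function. An affine function has the same energy on all such configurations. By the universal optimality of the regular tetrahedron and icosahedron \cite{CK}, these realize the minimum for $k=4$ and $k=12$. For surfaces with equal boundary lengths this gives $\sigma_1L\leq13.669$ and $\sigma_1L\leq18.070$ respectively.
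\end{remark}

\section{Surfaces constructed from packings}\label{section:converse}

In this section we show that the necessary condition of Theorem \ref{theorem:packing} becomes sufficient when the caps can actually be packed. The surface is obtained by removing a concentric disk from each cap.

\begin{theorem}\label{theorem:converse}
Let $\ell_1,\ldots,\ell_k\in(0,2\pi)$, and suppose that $S^2$ contains pairwise disjoint closed caps of areas $A(\ell_1),\ldots,A(\ell_k)$. Then there is a compact surface of genus zero whose boundary components have lengths $\ell_1,\ldots,\ell_k$ and for which $\sigma_1\geq1$.
\end{theorem}

\begin{proof}
The condition $\sigma_1\geq1$ says that the quadratic form
\[
     Q(f)=\int_\sig|\n f|^2-\int_{\p\sig}f^2\,ds
\]
has index at most one. This property persists if the boundary arclength is decreased. Since a cap can be slightly enlarged, we may therefore assume that none of the caps is a hemisphere. We will compare $Q$ with the form $\hat Q(f)=\int_{S^2}(|\n f|^2-2f^2)$, which has index one.

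Consider one of the caps, $C=\{x\cdot p>y\}$, of area $2\pi w$. We use the notation of Section \ref{section:caps}, with $\mu=\mu(w)$, and we have $y\neq0$. Put $x\cdot p=\tanh r$. Then $C=\{r>u\}$, and the round metric is $(dr^2+d\theta^2)/\cosh^2r$. Remove the disk $\{r>u+S\}$ from $C$. In the coordinate $t=r-2u$, the remaining collar is $-u<t\leq T$. Doing this in every cap produces the surface $\sig$. We give it a conformal metric whose arclength on each boundary circle is the corresponding $\mu\,d\theta$.

We separate variables in the cap and in the collar. For the Fourier mode of order $n\geq0$, the regular solution of $(\Delta+2)f=0$ in the cap has radial part
\[
      \hat\psi_n=e^{-nr}(n+\tanh r).
\]
The harmonic function in the collar which satisfies the Steklov condition $f_t=\mu f$ at $t=T$ has radial part
\[
     \psi_0=1-\mu(T-t),\qquad \psi_n=\cosh\left(n(T-t)-\artanh(\mu/n)\right)\quad(n\geq1).
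\]
By \eqref{eq:S} we have $\psi_0(-u)=\mu y/q$. So none of these functions vanishes on $\p C$. Those with $n\geq1$ are positive. Each of $\hat\psi_0$ and $\psi_0$ has one interior zero if $y<0$, and none if $y>0$. By Sturm's theorem, the restrictions of $\hat Q$ to the cap and of $Q$ to the collar, with the Dirichlet condition on $\p C$, are nondegenerate and have the same index.

Let $\sig_0$ be the complement of the caps. Every $f\in H^1(\sig_0)$ extends uniquely by the solutions above, both to $S^2$ and to $\sig$. These extensions are orthogonal, for $\hat Q$ and for $Q$ respectively, to the functions which vanish on $\sig_0$. It therefore suffices to show that $Q$ of the extension to $\sig$ is at least $\hat Q$ of the extension to $S^2$.

On $\sig_0$ the integrand of $Q$ is at least that of $\hat Q$. In the cap and in the collar, the mode of order $n$ contributes its squared $L^2(d\theta)$ norm on $\p C$ multiplied by $\hat\lambda_n=-\hat\psi_n'/\hat\psi_n$ and by $\lambda_n=-\psi_n'/\psi_n$ respectively, both evaluated on $\p C$. We find
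\[
    \hat\lambda_n=n-\frac q{n+y},\qquad \lambda_0=-\frac qy,\qquad
    \lambda_n=n\tanh\left(nS-\artanh(\mu/n)\right)\quad(n\geq1).
\]
Thus $\lambda_0=\hat\lambda_0$ and $\lambda_1=y=\hat\lambda_1$. It remains to prove that $\lambda_n\geq\hat\lambda_n$ for $n\geq2$.

Applying the increasing function $\lambda\mapsto(n+\lambda)/(n-\lambda)$, we see that this inequality is equivalent to $X_n\geq Y_n$, where
\[
     X_n=e^{2nS}\,\frac{n-\mu}{n+\mu},\qquad Y_n=\frac{2n(n+y)-q}q .
\]
We have $X_1=Y_1$. By Lemma \ref{lemma:concave}, $X_{n+1}/X_n>e^{2S}>7$ for all $n\geq1$. For $n\geq2$,
\[
     \frac{Y_{n+1}}{Y_n}\leq1+\frac{4n+4}{2n^2-2n-1}\leq5 .
\]
So we need only compare $X_2/X_1$ with
\[
      \frac{Y_2}{Y_1}=\frac{7+4y+y^2}{(1+y)^2}.
\]
If $y>0$, this ratio is less than $7$. If $y<0$, it is less than $7(1+y)^{-2}$. In the latter case $T=\mu^{-1}-a(y)>1+2|u|$, so $e^{2T}>e^2(1+y)^{-2}$, and
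\[
    \frac{X_2}{X_1}=e^{2S}e^{2T}\,\frac{2-\mu}{2+\mu}>\frac{e^4}{3(1+y)^2}>\frac{Y_2}{Y_1}.
\]
Hence $X_n\geq Y_n$ for all $n\geq1$, and $Q$ has index at most one.
\end{proof}

\begin{corollary}
For each $k\geq2$, the supremum of $\sum A(\sigma_1L_i)$ over surfaces of genus zero with $k$ boundary components is $4\pi$.

Moreover, let disjoint closed caps of areas $A(\ell_1),\ldots,A(\ell_m)$ be given, and let $\ep>0$. Then there is a surface of genus zero, with at least $m$ boundary components, such that $\sigma_1L_i\geq\ell_i$ for $i\leq m$ and $\sum A(\sigma_1L_i)>4\pi-\ep$.
\end{corollary}

\begin{proof}
For the first assertion, apply Theorem \ref{theorem:converse} to two nearly complementary caps and $k-2$ small caps between them. For the second, use the Vitali covering theorem to add finitely many disjoint caps to the given ones, so that the total area exceeds $4\pi-\ep$.
\end{proof}

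Since $A(\ell)\sim\ell/2$ as $\ell\to0$, packings by small caps which nearly exhaust the sphere give surfaces with $\sigma_1L$ arbitrarily close to $8\pi$. This recovers the theorem of Girouard and Lagac\'e \cite{GL} in genus zero.

\end{document}
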